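\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheoremstyle{res}{\topsep}{\topsep}{\itshape}{}{\scshape}{.~---}{.5em}{}
\newtheoremstyle{dfn}{\topsep}{\topsep}{\normalfont}{}{\scshape}{.~---}{.5em}{}
\theoremstyle{res}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{propdef}[thm]{Proposition-Definition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{dfn}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nbs}[thm]{Notations}
\newtheorem{rk}[thm]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
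\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GC}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\II}{\mathbb I}
\newcommand{\M}{\mathrm M}
\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\wt}{\widetilde}

\title{Finite quantum groupoids and existence of symmetries\\ on classifiable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove an existence theorem for actions of a unitary fusion category on a unital stably finite classifiable C*-algebra $A$. An action of the fusion ring on the K-theory and the traces of $A$ comes from an outer action on $A$ as soon as its K-theoretic part is realized on some separable nuclear C*-algebra satisfying the UCT. One hypothesis on the traces is needed; it holds for all groups and for all algebras with a unique trace. The construction takes place on the other side of the Takesaki-Takai duality for the associated finite quantum groupoid. We deduce that every automorphism of order $n$ of the Elliott invariant of a unital classifiable C*-algebra lifts to an automorphism of order $n$. This answers Blackadar's lifting question for simple unital AF-algebras. We also obtain a local-global principle for the fusion categories which act on the Jiang-Su algebra, and we show that some of them have no fibre functor.

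\medbreak
\noindent{\bf Keywords} Fusion categories, quantum groupoids, Takesaki-Takai duality, Elliott invariant, Jiang-Su algebra.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Blackadar asked whether an automorphism of order two of the scaled ordered group $K_0(A)$ of an AF-algebra $A$ is always induced by an automorphism of order two of $A$ (10.11.3 \cite{Bl}). The question makes sense for every finite group and every C*-algebra which is classified by K-theory and traces. The classification theorem lifts each automorphism of the invariant separately, but the lifts need not satisfy the relations of the group.

For Kirchberg algebras, the problem was studied by Benson, Kumjian and Phillips \cite{BKP} and by Spielberg \cite{Sp}. Katsura \cite{Ka} then solved it for all finite groups with cyclic Sylow subgroups. In the stably finite case, Barlak and Szab\'o \cite{BS} lift actions of a finite group $G$ to algebras which absorb the UHF-algebra $\M_{|G|^\infty}$, and Zhang \cite{Zh} treats certain symmetries of simple AF-algebras.

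\medskip

The same problem arises for unitary fusion categories, which act by bimodules. Actions obtained as limits of finite-dimensional ones have been classified by Chen, Hern\'andez Palomares and Jones \cite{CHJ}. Evans and Jones \cite{EJ} have built actions on noncommutative tori, and Kitamura \cite{Ki1} has given a general method for Kirchberg algebras.

The basic test case is the Jiang-Su algebra $\cZ$, because a category which acts on $\cZ$ acts on every classifiable algebra; see \cite{STW} for questions on this subject. Evington and Gir\'on Pacheco \cite{EG} have proved that the category of $G$-graded Hilbert spaces twisted by a 3-cocycle acts on $\cZ$ only if the cocycle is a coboundary, that is, only if the category has a fibre functor. Kitamura \cite{Ki2} has recently produced quantum symmetries of classifiable algebras from discrete quantum groups. To our knowledge, no fusion category without a fibre functor was known to act on $\cZ$.

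\medskip

A unitary fusion category is the representation category of a finite-dimensional measured quantum groupoid. In \cite{Cr}, continuing the work \cite{BC}, Crespo develops equivariant Kasparov theory for regular measured quantum groupoids on a finite basis. His method is to move an action to a place where it is easier to handle. Takesaki-Takai duality exchanges the actions of a groupoid and of its dual up to Morita equivalence, and an action of a colinking groupoid carries information from one corner to the other. Arano, Kitamura and Kubota \cite{AKK} have given a version for tensor categories.

\medskip

In this article, we apply this method to the existence problem. Let $\cC$ be a unitary fusion category and $A$ a unital stably finite classifiable C*-algebra. Suppose that the fusion ring acts compatibly on $K_*(A)$ and on the affine functions on the trace simplex, and that the second action is admissible in the sense of \ref{adm}. Our main result (Theorem \ref{main}) states that these data come from an outer action of $\cC$ on $A$ if, and only if, the module $K_*(A)$ comes from an action on some separable nuclear C*-algebra satisfying the UCT. Thus stable finiteness creates no obstruction beyond those which are already present for $A\tens\mathcal O_\infty$. We draw the following consequences:
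\begin{itemize}
\item every action of a finite group with cyclic Sylow subgroups on the Elliott invariant of a unital classifiable C*-algebra lifts to the algebra; in particular, Blackadar's question has a positive answer for all simple unital AF-algebras and all finite orders (\ref{blackadar});
\item a unitary fusion category acts on $\cZ$ if, and only if, it acts on finitely many UHF-algebras of infinite type with no common prime (\ref{JS});
\item there are infinitely many unitary fusion categories which act outerly on $\cZ$ and have no fibre functor (\ref{galois}).
\end{itemize}
We do not treat non-simple AF-algebras. For a group with a non-cyclic Sylow subgroup, we reduce the lifting problem to the purely infinite case, which we do not decide.

\medskip

By duality, an action by bimodules is Morita equivalent to the dual action on the crossed product of an algebra over the quantum groupoid. Such algebras have strictly equivariant homomorphisms, unitizations and fibre products. We make all our modifications on that side and take the crossed product at the end. In the finite-dimensional setting the duality is elementary, and we include its proof. The examples without a fibre functor are obtained by moving group actions across a linking category.

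Several steps have non-equivariant ancestors. We put the traces on an AF quotient and the rest of the K-theory in an ideal, as Elliott does in his range theorem \cite{El}. We use the quasidiagonality of cones to get residually finite-dimensional algebras, as Dadarlat does in \cite{Da}. Simplicity is forced by inserting point evaluations, as in \cite{El,JSu}.

\medskip

The plan is the following.\newline
$\bullet$ {\it Chapter 1.} We fix our notations.\newline
$\bullet$ {\it Chapter 2.} We describe algebras over a fusion category, their crossed products and the duality.\newline
$\bullet$ {\it Chapter 3.} We build an inductive system with the prescribed K-theory and traces.\newline
$\bullet$ {\it Chapter 4.} We deform its connecting maps and prove the existence theorem.\newline
$\bullet$ {\it Chapter 5.} We apply the theorem to finite groups and to the Jiang-Su algebra.\newline
$\bullet$ {\it Chapter 6.} The appendix states the results that we quote.

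\section{Preliminary notations}

$\bullet$ The symbol $\tens$ denotes the minimal tensor product and $\K$ the compact operators. Let $\cN$ be the class of separable nuclear C*-algebras satisfying the UCT. It contains $\cZ$ and the separable type I algebras. It is closed under Morita equivalence, tensor products and countable inductive limits, and it has the two-out-of-three property for extensions \cite{Bl,RS}. We call {\it classifiable} a unital simple $\cZ$-stable algebra in $\cN$.

\smallskip\noindent
$\bullet$ Traces are densely defined and lower semicontinuous. If $p\in\M_k(E)$ is a full projection, the traces on $E$ with $\tau(p)=1$ form a simplex $T(E,p)$, which is the space of tracial states of $p\M_k(E)p$. We write $\Aff(E)$ for the order unit space of continuous real affine functions on $T(E,p)$, and $\rho_E:K_0(E)\to\Aff(E)$ for the pairing. We extend these functions linearly to the cone of all traces. If $A$ is unital, we take $p=1$, and the {\it Elliott invariant} of $A$ is $(K_0(A),[1],K_1(A),\Aff(A),\rho_A)$.

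\smallskip\noindent
$\bullet$ We put $\II:=[-\infty,\infty)$ and $\mathfrak A(E):=C_b(\II,E)/C_0(\II,E)$. The ideal $C_0(\II,E)$ is contractible. Hence evaluation at $-\infty$ gives a natural map $K_*(\mathfrak A(E))\to K_*(E)$. For a *-homomorphism $\psi:B\to\mathfrak A(E)$, we denote by $\psi_*:K_*(B)\to K_*(E)$ the resulting map. We put $S^2B:=C_0(\mathbb R^2)\tens B$ and identify $K_*(S^2B)$ with $K_*(B)$.

\smallskip\noindent
$\bullet$ We fix a strict unitary fusion category $\cC$, with unit $\one$ and dimension function $d$. We write $XY$ for $X\tens Y$ and $\cC(X,Y)$ for the space of morphisms from $X$ to $Y$. Sums indexed by $Y$ run over the classes of simple objects. Let $R$ be the fusion ring, ordered by the cone of classes of objects. We set
\[
\Omega:=\bigoplus_Y Y,\qquad c:=\sum_Y\bar YY\in R.
\]
By Frobenius reciprocity, $\Omega X\geqslant\Omega$ and $X\Omega\geqslant\Omega$ for every object $X\neq0$.

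\section{Algebras over a fusion category}

\subsection{Crossed product and duality}

\begin{defin}
An {\it action} of $\cC$ on a separable C*-algebra $E$ is a unitary tensor functor $\alpha$ from $\cC$ to the category of countably generated Hilbert $E$-modules with a non-degenerate left action of $E$ by compact operators. The morphisms of this category are the adjointable bimodule maps. The action is {\it outer} if $\alpha$ is fully faithful.
\end{defin}

Tensoring with the bimodules $\alpha(X)$ makes $K_*(E)$ a right $R$-module, and likewise $\Aff(E)$ when it is defined. Actions, outerness and these modules are transported by Morita equivalences.

\begin{defin}
A {\it unital $\cC$-algebra} is a C*-category $\bE$ with the same objects as $\cC$, together with a *-functor $\cC\to\bE$ which is the identity on objects, and *-functors
\[
\bE(X,X')\to\bE(XZ,X'Z)\,;\ a\mapsto a\tens1_Z\qquad(Z\in\cC)
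\]
which extend those of $\cC$. We require that $a\tens1_\one=a$, that $(a\tens1_Z)\tens1_{Z'}=a\tens1_{ZZ'}$, and that
\begin{equation}\label{inter}
(1_{X'}\tens t)(a\tens1_Z)=(a\tens1_{Z'})(1_X\tens t),\quad\text{for all }t\in\cC(Z,Z').
\end{equation}
A {\it $\cC$-algebra} is a closed ideal of a unital $\cC$-algebra which is stable under the functors $-\tens1_Z$. A {\it morphism} of $\cC$-algebras is a family of linear maps $\bE(X,X')\to\bF(X,X')$ which respects products, adjoints, multiplication by morphisms of $\cC$ and the functors $-\tens1_Z$. It need not be unital.
\end{defin}

These are the C*-algebra objects of \cite{JP}. They give a coordinate-free description of the $\mathcal G$-C*-algebras of \cite{Cr}, for a finite quantum groupoid $\mathcal G$ with representation category $\cC$. Our proofs use only the definition above.

\begin{nbs}
\begin{itemize}
\item We denote by $\bC$ the category $\cC$, regarded as a $\cC$-algebra. The {\it unitization} of $\bE$ is given by $\bE^+(X,X'):=\bE(X,X')\oplus\cC(X,X')$.
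\item For an object $U\neq0$, the {\it amplification} $\bE^U$ is given by $\bE^U(X,X'):=\bE(UX,UX')$. An isometry $U\to V$ identifies $\bE^U$ with a corner of $\bE^V$. Elements of $\bE^{U\oplus V}$ are written as block matrices. The elements of $\bC^U\subset(\bE^+)^U$ are called {\it scalar}.
\item Tensor products with C*-algebras, algebras of continuous functions, quotients, fibre products and inductive limits are formed in each morphism space separately.
\end{itemize}
\end{nbs}

\begin{propdef}
The {\rm crossed product} of a $\cC$-algebra $\bE$ is the C*-algebra $E:=\bE(\Omega,\Omega)$. If it is separable, the modules $\alpha(X):=\bE(\Omega,\Omega X)$, with the left action $a\mapsto a\tens1_X$, define an action of $\cC$ on $E$. We call it the {\rm dual action}.
\end{propdef}

\begin{proof}
Every object is contained in a multiple of $\Omega$, so $\K(\alpha(X))=\bE(\Omega X,\Omega X)$. By \eqref{inter}, Frobenius reciprocity is an isomorphism of left $E$-modules $\bE(\Omega,\Omega X)\simeq\bE(\Omega\bar X,\Omega)$. Hence the left action is non-degenerate. It follows that $\xi\tens\eta\mapsto(\xi\tens1_Z)\eta$ is a unitary from $\alpha(X)\tens_E\alpha(Z)$ onto $\alpha(XZ)$. These unitaries are natural and associative.
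\end{proof}

{\it A $\cC$-algebra is always denoted by a bold letter, and its crossed product by the same letter in italics.} Each space $\bE(X,X')$ is a finite sum of corners of $E$. Injectivity, surjectivity and density can therefore be checked on crossed products.

We put $K_*(\bE):=K_*(E)$. The module structure is given by $[e]X=[e\tens1_X]$ on classes of projections of $\bE^+$. On affine functions it is given by $(fX)(\tau)=f(\tau^X)$, where $\tau^X(a):=\tau(a\tens1_X)$. Morphisms of $\cC$-algebras induce $R$-linear maps. Since $U\Omega\geqslant\Omega$, the crossed product of $\bE^U$ is Morita equivalent to $E$. We identify $K_*(\bE^U)$ with $K_*(\bE)$ in this way. Note that $K_0(\bC)=R$ and $K_0(\bE^+)=K_0(\bE)\oplus R$.

The next result is the form of Takesaki-Takai duality that we need (cf.\ \cite{BC,Cr,AKK}).

\begin{prop}\label{duality}
Every action $\alpha$ of $\cC$ on a separable C*-algebra $B_0$ is Morita equivalent to a dual action.
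\end{prop}

\begin{proof}
Let $\bB(X,X'):=\K(\alpha(X),\alpha(X'))$. Define $a\tens1_Z$ by means of the unitaries $\alpha(X)\tens_{B_0}\alpha(Z)\simeq\alpha(XZ)$. Then $\bB$ is an ideal of the unital $\cC$-algebra of all adjointable operators. The module $\alpha(\Omega)$ contains $B_0$, so it is an imprimitivity $B$-$B_0$-bimodule. We have $\bB(\Omega,\Omega X)=\alpha(\Omega)\tens_{B_0}\alpha(X)\tens_{B_0}\alpha(\Omega)^*$, compatibly with the tensor structures.
\end{proof}

\subsection{Elementary algebras and canonical morphisms}

A morphism $\bC^U\to\bC^V$ defines a module *-functor on the objects $UX$. It extends to their subobjects, hence to all of $\cC$. It is then left multiplication by the image $W$ of $\one$. So the morphism is of the form $t\mapsto(1_W\tens t)\oplus0$, for a unitary decomposition $V\simeq WU\oplus V^0$.

\begin{defin}
A $\cC$-algebra is {\it elementary} if it is a finite direct sum $\bigoplus_j\bC^{U_j}$. By the above, the morphisms $\bigoplus_j\bC^{U_j}\to\bigoplus_i\bC^{V_i}$ are given by unitary decompositions
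\[
V_i\simeq\Big(\bigoplus_jW_{ij}U_j\Big)\oplus V_i^0.
\]
We call the $W_{ij}$ the {\it multiplicities} and the $V_i^0$ the {\it defects} of the morphism. The induced map on $K_0$ is left multiplication by the matrix $(W_{ij})$. The morphism is {\it ample} if $W_{ij}\geqslant3\Omega$ and $V_i^0\geqslant\Omega$ for all $i,j$.
\end{defin}

\begin{rk}\label{rkfull}
A composition of ample morphisms is ample. If all the multiplicities of a morphism contain $\Omega$, then it sends every nonzero element of the crossed product to a full element, because $\Omega X\geqslant\Omega$ for $X\neq 0$.
\end{rk}

The following lemma turns non-equivariant maps into equivariant ones.

\begin{lem}\label{canon}
For every $\cC$-algebra $\bE$, there are natural injective morphisms
\[
\delta:\bE\to E\tens\bC^\Omega,\qquad\mu:E\tens\bC^\Omega\to\bE^{\Omega\Omega}.
\]
Under the identification $K_0(E\tens\bC^\Omega)=K_0(E)\tens R$, we have $\delta_*(x)=\sum_Yx\bar Y\tens Y$ and $\mu_*(x\tens r)=xr$.
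\end{lem}

\begin{proof}
For $a\in E$ and $t\in\cC(\Omega X,\Omega X')$, put $\mu(a\tens t):=(a\tens1_{\Omega X'})(1_\Omega\tens t)$. This is a morphism by \eqref{inter}. It is injective because each map $a\mapsto a\tens1_Y$ is injective, as $\one\leqslant Y\bar Y$.

Consider the C*-category whose objects are the finite direct sums of symbols $X\boxtimes Z$, with morphism spaces $\bE(X,X')\tens\cC(Z,Z')$. In it, $(E\tens\bC^\Omega)(X,X')$ is the space of morphisms from $\Omega\boxtimes\Omega X$ to $\Omega\boxtimes\Omega X'$. Frobenius reciprocity, normalized by square roots of dimensions, gives unitaries of $\cC\boxtimes\cC$
\[
v_X:\bigoplus_YX\bar Y\boxtimes Y\longrightarrow\bigoplus_Y\bar Y\boxtimes YX\subset\Omega\boxtimes\Omega X
\]
(these are the usual unitaries of the Longo-Rehren construction, cf.\ \cite{Iz}). They are natural in $X$ and satisfy $v_{XZ}=(v_X\tens1_Z)(1_X\tens v_Z)$. Here $1_X$ is put on the left of the first leg, and $1_Z$ on the right of the second leg. For $a\in\bE(X,X')$, set
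\[
\delta(a):=v_{X'}\Big(\bigoplus_Y(a\tens1_{\bar Y})\boxtimes1_Y\Big)v_X^*.
\]
This map is injective and respects products and adjoints. It respects multiplication by $\cC$ by naturality. It commutes with $-\tens1_Z$ by the formula for $v_{XZ}$ and \eqref{inter}. The formulas in K-theory are clear on projections of $\bE^+$, and they pass to $\bE$ by naturality.
\end{proof}

\section{An inductive system with prescribed invariant}

\subsection{An AF model for the traces}

\begin{defin}\label{adm}
Let $\Delta$ be a nonempty metrizable Choquet simplex. A right $R$-module structure on $\Aff(\Delta)$ is {\it admissible} if every object acts by a positive linear operator and $c$ acts by a scalar. We denote this scalar by $c$ as well; we have $c\geqslant1$.
\end{defin}

Positivity is necessary for the structure to come from an action. The condition on $c$ is automatic if $\Delta$ is a point. It is also automatic if all simple objects are invertible, that is, for actions of groups with or without a 3-cocycle.

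\begin{nbs}\label{Gamma}
We fix an admissible structure on $\Aff(\Delta)$. We also fix a countable dense $\Q(c)$-subspace $\Gamma\subset\Aff(\Delta)$ which contains $1$ and is stable under $R$. We order $\Gamma$ by the cone $\Gamma_+$ consisting of $0$ and the strictly positive functions.

Every object $X\neq0$ preserves strict positivity. Indeed, suppose that $f$ is strictly positive and $(fX)(\tau)=0$. Then $(gX)(\tau)=0$ for all $g$, by positivity. For $g=f\bar X$, this contradicts $f\bar XX\geqslant f$.
\end{nbs}

\begin{lem}\label{shen}
The ordered $R$-module $\Gamma$ is the limit of a sequence $R^{k_1}\to R^{k_2}\to\cdots$ given by matrices all of whose entries are $\geqslant3\Omega$.
\end{lem}

\begin{proof}
Call an $R$-linear map $f:R^k\to\Gamma$ {\it strict} if it sends the $k$ generators to strictly positive functions. We show that a strict map $f$ factors as $f'\theta$, where $f'$ is strict, $\ker\theta=\ker f$ and all entries of $\theta$ are $\geqslant3\Omega$.

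By \ref{EHS}, we have $c^{-1}f=\beta_2\beta_1$ for positive additive maps $\beta_1:R^k\to\Z^l$ and $\beta_2:\Z^l\to\Gamma$ with $\ker\beta_1=\ker f$. We average this factorization, as in Higman's criterion for projectivity. Define $\theta_1:R^k\to\Z^l\tens R=R^l$ and $f_1:R^l\to\Gamma$ by
\[
\theta_1(x):=\sum_Y\beta_1(x\bar Y)\tens Y,\qquad f_1(v\tens r):=\beta_2(v)r.
\]
Both maps are positive. The map $\theta_1$ is $R$-linear because $\sum_YZ\bar Y\tens Y=\sum_Y\bar Y\tens YZ$. We have $f_1\theta_1(x)=c^{-1}f(x)\sum_Y\bar YY=f(x)$, and $\theta_1$ vanishes on $\ker f$. We delete the generators of $R^l$ which $f_1$ sends to $0$, so that $f_1$ is strict.

Let $J$ be the $l\times l$ matrix with all entries $1$, and put $\theta_2:=N+3\Omega J$. For a large integer $N$, this matrix is invertible over $R\tens\Q$, and $N\theta_2^{-1}$ is close to the identity. Then $f':=f_1\theta_2^{-1}$ is strict. No column of $\theta_1$ is zero, so $\theta:=\theta_2\theta_1$ has the required properties.

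We apply this factorization repeatedly. Before the $n$-th step, we add a generator which is sent to the $n$-th nonzero element of $\Gamma_+$. The limit maps injectively to $\Gamma$, and its positive cone maps onto $\Gamma_+$.
\end{proof}

\begin{nbs}\label{D}
We realize the matrices of \ref{shen} by unital morphisms of elementary algebras $\bF_n\to\bF_{n+1}$, with limit $\bF$. We put
\[
\bD_n:=\bF_n^{\Omega\Omega}\tens\M_n,\qquad\bD:=\bF^{\Omega\Omega}\tens\K=\overline{\textstyle\bigcup_n\bD_n}.
\]
The inclusions $\bD_n\subset\bD_{n+1}$ are ample. The algebra $D$ is AF and $K_0(D)=\Gamma$. Since $\Gamma$ is dense in $\Aff(\Delta)$, the traces on $D$ which are normalized on $1\in\Gamma$ form the simplex $\Delta$. The identification $\Aff(D)=\Aff(\Delta)$ is $R$-linear, again by density.
\end{nbs}

\subsection{Resolution by functions on a half-line}

In this paragraph, we fix a $\cC$-algebra $\bB$ with $B\in\cN$, and an $R$-linear map $\rho:K_0(B)\to\Gamma$.

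\begin{lem}\label{asym}
There is an injective morphism $\varphi:S^2\bB\to\mathfrak A(\bD)$ with $\varphi_*=\rho$ on $K_0$.
\end{lem}

\begin{proof}
By \ref{CH}, there is a *-homomorphism $\psi:S^2B\to\mathfrak A(F\tens\K)$ with $\psi_*=c^{-1}\rho$. We first make it injective. The algebra $S^2B$ is contained in a cone $Q$. Let $(h_s)_{s\in[0,1]}$ be a path of endomorphisms of $Q$ from $0$ to $\id$. Let $\sigma_k:Q\to\K$ be asymptotically multiplicative and asymptotically isometric completely positive contractions (cf.\ \ref{Voi}). For $t\in[k,k+1]$, consider the map $\sigma_k\circ h_{|\sin\pi t|}$, and take the zero map for $t\leqslant1$. These maps define an injective *-homomorphism $Q\to\mathfrak A(\K)$. Its restriction to $S^2B$ is zero in K-theory. We add this restriction to $\psi$ as a direct summand.

Now let $\varphi$ be the composition
\[
S^2\bB\xrightarrow{\ \delta\ }S^2B\tens\bC^\Omega\xrightarrow{\psi\tens\id}\mathfrak A(F\tens\bC^\Omega\tens\K)\xrightarrow{\ \mu\ }\mathfrak A(\bD).
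\]
It is injective, and $\varphi_*(x)=\sum_Yc^{-1}\rho(x\bar Y)Y=\rho(x)$ by \ref{canon}.
\end{proof}

\begin{propdef}\label{P}
Let $\bP\subset C_b(\II,\bD)$ be the inverse image of $\varphi(S^2\bB)$, and let $\pi:\bP\to\bD$ be the evaluation at $-\infty$. For $n\geqslant1$, let $\bP_n$ consist of the $f\in\bP$ such that
\[
f\text{ is constant on }[-\infty,-n]\quad\text{and}\quad f([-\infty,m])\subset\bD_m\ \text{ for all integers }m\geqslant n.
\]
\begin{enumerate}
\item We have $P\in\cN$ and $K_*(P)=K_*(B)$ as $R$-modules. The morphism $\pi$ is surjective and $\pi_*=\rho$ on $K_0$.
\item After replacing $(\bD_n)$ by a subsequence, the $\bP_n$ increase and have dense union in $\bP$. Moreover, $P_n\in\cN$ and $\pi(\bP_n)=\bD_n$.
\end{enumerate}
\end{propdef}

\begin{proof}
1. The algebra $\bP$ is an extension of $S^2\bB$ by the contractible algebra $C_0(\II,\bD)$.

2. Let $(f_i)$ be a dense sequence in $P$. By compactness, we can choose the subsequence so that $f_i([-\infty,m+1])$ lies within $1/m$ of $D_m$ for all $i\leqslant m$. Let $\mathsf e_m:D\to D_m$ be contractive projections. For $t\in[m,m+1]$, put
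\[
f_i'(t):=(m+1-t)\,\mathsf e_m(f_i(t))+(t-m)\,\mathsf e_{m+1}(f_i(t)),
\]
and extend $f_i'$ by a constant to $[-\infty,1]$. Then $f_i-f_i'\in C_0(\II,D)$ and $f_i'\in P_1$. So $P_n\to S^2B$ is surjective for all $n$. Its kernel is a $C_0(\II)$-algebra with finite-dimensional fibres, hence of type I. The union of these kernels is dense in $C_0(\II,D)$, and $\pi$ maps the $n$-th kernel onto $D_n$.
\end{proof}

\subsection{Adjunction of a scalar block}

We now also fix $u\in K_0(B)$ with $\rho(u)=1$. The algebra $P$ has the right K-theory, but it has no full projection and too many traces. We correct both defects by adding a trivial extension to the extension defined by $\pi$.

\begin{nbs}\label{An}
\begin{itemize}
\item Write $\bD_n=\bigoplus_j\bC^{U_{n,j}}$ and put $U_n:=\bigoplus_jU_{n,j}$. Let $\iota_n:\bD_n\to\bC^{U_n}$ be the block diagonal inclusion.
\item Split the inclusion $\bD_n\subset\bD_{n+1}$ as an orthogonal sum $\theta_n'+\theta_n''$. Here $\theta_n''$ takes its values in the first summand of $\bD_{n+1}$, with all multiplicities equal to $\Omega$. The multiplicities of $\theta_n'$ are then $\geqslant2\Omega$.
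\item The morphism $\iota_{n+1}\theta'_n$ contains a copy of $\iota_n$. We use it to regard $U_n$ as a subobject of $U_{n+1}$. We get orthogonal sums
\[
\iota_{n+1}\theta_n'=\iota_n+\gamma_n',\qquad\iota_{n+1}|_{\bD_n}=\iota_n+\gamma_n,\qquad\text{where }\gamma_n:=\gamma_n'+\iota_{n+1}\theta_n''.
\]
The multiplicities of $\gamma_n$ are $\geqslant\Omega$.
\item Let $\bL_n:=(\bP_n^+)^{\one\oplus U_n}$, so that $\bL_n\subset\bL_{n+1}$. Its elements are functions from $\II$ to $(\bD^+)^{\one\oplus U_n}$ with constant scalar part. We define
\[
\bA_n:=\{a\in\bL_n\,;\ a(-\infty)=\diag(x,\iota_n(x))\text{ for some }x\in\bD_n\},\qquad\pi_n(a):=x.
\]
\item We have morphisms
\[
j_n:\bP_n\to\bA_n\,;\ f\mapsto\diag(f,\iota_n\pi(f)),\qquad\phi_n:\bA_n\to\bA_{n+1}\,;\ a\mapsto a+\gamma_n\pi_n(a).
\]
They satisfy $\phi_nj_n=j_{n+1}|_{\bP_n}$ and $\pi_{n+1}\phi_n=\pi_n$. The $\phi_n$ are injective.
\end{itemize}
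\end{nbs}

\begin{lem}\label{KAn}
\begin{enumerate}
\item We have $A_n\in\cN$, and $j_n$ is an isomorphism in K-theory. Hence $\varinjlim K_*(A_n)=K_*(B)$ as $R$-modules.
\item If $a\in\M_k(A_n)$ and $\pi_n(a)\neq0$, then $\phi_n(a)$ is full in $\M_k(A_{n+1})$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $\mathbf I_n$ be the kernel of $\pi$ on $\bP_n$. The kernel of $\pi_n$ is $\mathbf I_n^{\one\oplus U_n}$. The morphism $j_n$ induces the corner inclusion on these kernels and the identity on the quotient $\bD_n$. We conclude by the five lemma.

2. We take $k=1$, the general case being the same. The ideal $I':=\ker\pi_{n+1}$ of $A_{n+1}$ is also an ideal of $L_{n+1}$. The element $\gamma_n(1)\phi_n(a)=\gamma_n\pi_n(a)$ is full in the scalar subalgebra of $L_{n+1}$, by \ref{rkfull}. This subalgebra contains the unit of $L_{n+1}$. So $I'\phi_n(a)I'$ spans a dense subspace of $I'$. Finally, the image of $\phi_n(a)$ in $D_{n+1}$ is full by \ref{rkfull}.
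\end{proof}

\begin{lem}\label{proj}
There exist integers $n_0,k$ and a projection $p_{n_0}\in\M_k(A_{n_0})$ whose class in the limit is $u$, and whose images $p_n\in\M_k(A_n)$ are full for all $n\geqslant n_0$.
\end{lem}

\begin{proof}
For large $n$, the class $u$ comes from compatible classes $u_n\in K_0(P_n)$. There is $r\in R$ such that $(u_n,r)\in K_0(\bP_n^+)$ is the class of a projection for all large $n$. By adding scalar projections, the same holds for $(u_n,r')$ whenever $r'\geqslant r$.

Put $y_n:=\pi_*(u_n)\in K_0(D_n)$. Its image in $\Gamma$ is $1$, so $y_n$ is positive and nonzero for large $n$. By ampleness,
\begin{equation}\label{grow}
\text{for every integer }N,\text{ we have }\iota_{n*}(y_n)\geqslant N\Omega\text{ for all large }n.
\end{equation}
So for some $n$ and $k$ there are projections $q\in\M_k(D_n)$ of class $y_n$ and $p\in\M_k(L_n)$ of class $(u_n,\iota_{n*}y_n)$. The projections $p(-\infty)$ and $\diag(q,\iota_n(q))$ lie in a finite-dimensional quotient of $\M_k(L_n)$, and they have the same class there. Hence they are conjugate by a unitary, and this unitary lifts. After conjugating $p$, we have $p\in\M_k(A_n)$ and $\pi_n(p)=q$.

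The composition $K_0(P_n)\to K_0(A_n)\to K_0(L_n)$ is $x\mapsto(x,\iota_{n*}\pi_*x)$, and the first arrow is bijective. So the second arrow is injective and $[p]=j_{n*}(u_n)$. By \ref{KAn} 2, we can take $n_0:=n+1$.
\end{proof}

From now on, $n\geqslant n_0$ and $\Aff(A_n)$ is defined by means of $p_n$.

\begin{lem}\label{traces}
The morphisms $\pi_n$ induce an isomorphism of complete order unit spaces $\varinjlim\Aff(A_n)\simeq\Aff(\Delta)$. It is $R$-linear, and it carries the limit of the pairings to $\rho$.
\end{lem}

\begin{proof}
Let $\tau_n\in T(A_n,p_n)$ be a compatible family of traces. By \ref{D} and \ref{P}, it is enough to show that $\tau_n$ vanishes on $\ker\pi_n$. This ideal is generated by its corner $I_n$. Let $y\in I_n$ be a positive contraction, and let $N\geqslant1$.

For $m>n$, we have $p_m=p_n+e$ in $\M_k(L_m)$, where $e$ is a scalar projection of class $\iota_{m*}y_m-\iota_{n*}y_n$. By \eqref{grow}, this class is $\geqslant N\Omega$ for large $m$. The unit of the upper left corner of $L_m$ is a scalar projection of class $\Omega$. So there are scalar partial isometries $w_1,\dots,w_N$ with this initial projection and with orthogonal ranges under $e$. The elements $w_iy^{1/2}$ belong to $\M_k(\ker\pi_m)$, and $\sum_iw_iyw_i^*\leqslant p_m$. Hence $N\tau_n(y)=N\tau_m(y)\leqslant1$. As $N$ is arbitrary, $\tau_n(y)=0$.
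\end{proof}

\section{The existence theorem}

\subsection{Deformation of the connecting maps}

The limit of $(A_n,\phi_n)$ has the required invariant, but it is not simple. We deform $\phi_n$ so that the ideal $\ker\pi_n$ becomes visible in the next quotient.

\begin{lem}\label{homotopy}
For each $n$, there exist an integer $r$ and a pointwise norm continuous path of morphisms $H_s:\bA_n\to\bA_{n+1}\tens\M_r$, $s\in[0,1]$, such that:
\begin{enumerate}
\item $H_0=\phi_n\tens1$;
\item if $a\in A_n$ does not vanish identically on $[-n,n]$, then $(\pi_{n+1}\tens\id)H_s(a)\neq0$ for some $s$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\leqslant n$, evaluation at $t$ maps $\bA_n$ into the elementary algebra $(\bD_n^+)^{\one\oplus U_n}$. Embed this algebra in some $\bC^V$. We obtain a path of morphisms $\kappa_t:\bA_n\to\bC^V$, $t\in[-n,n]$, such that $\kappa_t(a)=0$ only if $a(t)=0$. Elements of $\bA_n$ are constant on $[-\infty,-n]$, so $\kappa_{-n}=\kappa\pi_n$ for a morphism $\kappa:\bD_n\to\bC^V$. Choose $r$ such that the multiplicities and the defect of $\kappa$ are $\leqslant r\Omega$.

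Let $\bC^{V'}$ be the corner of the first summand of $\bD_{n+1}$ which is orthogonal to $\theta_n'(1)$. The morphism $\theta_n''\tens1:\bD_n\to\bC^{V'}\tens\M_r=\bC^{rV'}$ has multiplicities $r\Omega$ and defect $\geqslant r\Omega$. So there is a decomposition $rV'\simeq V\oplus V''$ in which $\theta_n''\tens1=\diag(\kappa,\kappa'')$, for some morphism $\kappa''$. Put
\[
\lambda_s:=\diag(\kappa_{(2s-1)n},\,\kappa''\pi_n):\bA_n\to\bD_{n+1}\tens\M_r.
\]
These morphisms are orthogonal to $\theta_n'(1)\tens1$, and $\lambda_0=\theta_n''\pi_n\tens1$.

Let $\chi:\II\to[0,1]$ be continuous, equal to $1$ on $[-\infty,-n-1]$ and to $0$ on $[-n,\infty)$. The function $g_s(a):t\mapsto\lambda_{s\chi(t)}(a)-\lambda_0(a)$ belongs to $\bP_{n+1}\tens\M_r$. We define
\[
H_s(a):=\phi_n(a)\tens1+(j_{n+1}\tens\id)(g_s(a))\in\bA_{n+1}\tens\M_r.
\]
We check that $H_s$ is a morphism by evaluating at each $t\in\II$. Write $x:=\pi_n(a)$ and $\iota:=\iota_{n+1}\tens\id$. For $t\geqslant-n$, we have
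\[
H_s(a)(t)=a(t)\tens1+\gamma_n'(x)\tens1+\iota\lambda_s(a).
\]
This is an orthogonal sum of three morphisms. For $t\leqslant-n$, we have $a(t)=\diag(x,\iota_n(x))$, and so
\[
H_s(a)(t)=\diag\big(\theta_n'(x)\tens1+\lambda_{s\chi(t)}(a),\ \iota(\theta_n'(x)\tens1+\lambda_s(a))\big).
\]
This is again an orthogonal sum of morphisms. Statement 1 is clear. Statement 2 follows from the formula $(\pi_{n+1}\tens\id)H_s(a)=\theta_n'(x)\tens1+\lambda_s(a)$.
\end{proof}

\begin{nbs}\label{tilde}
Fix $n$, and let $r$ and $H_s$ be as in \ref{homotopy}. By \ref{Zfacts}, the algebra
\[
Z_r:=\{f\in C([0,1],\M_r)\,;\ f(0),f(1)\in\GC1\}
\]
embeds unitally in $\cZ$. The trace of $\cZ$ restricts to $f\mapsto\int\mathrm{tr}(f)\,d\nu$ for a probability measure $\nu$ on $[0,1]$. Choose a continuous surjection $\sigma:[0,1]\to[0,1]$ supported in a subinterval of $(0,1)$ of $\nu$-measure at most $2^{-n}$. The family $(H_{\sigma(x)})_{x\in[0,1]}$ is an injective morphism
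\[
\Phi_n:\bA_n\to\bA_{n+1}\tens Z_r\subset\bA_{n+1}\tens\cZ,
\]
which is homotopic to $\phi_n\tens1$. We put
\[
\wt\bA_n:=\bA_n\tens\cZ^{\tens n},\qquad\wt\phi_n:=\Phi_n\tens\id,\qquad\wt\bA:=\varinjlim(\wt\bA_n,\wt\phi_n).
\]
We regard the $\wt\bA_n$ as subalgebras of $\wt\bA$, and we denote by $p\in\M_k(\wt A)$ the image of $p_{n_0}\tens1$. In $\M_k(\wt A_n)$, this projection is homotopic to $p_n\tens1$, hence full.
\end{nbs}

\begin{prop}\label{simple}
The algebra $A':=p\M_k(\wt A)p$ is classifiable.
\end{prop}

\begin{proof}
It belongs to $\cN$, and it is $\cZ$-stable by \ref{Zfacts}. Let $J$ be a nonzero closed ideal of $\wt A$. Since $\cZ$ is simple and nuclear, we have $J\cap\wt A_n=J_n\tens\cZ^{\tens n}$ for an ideal $J_n$ of $A_n$. If $a\in J_n$, then $\Phi_n(a)$ vanishes in $(A_{n+1}/J_{n+1})\tens Z_r$. Hence
\[
H_s(J_n)\subset J_{n+1}\tens\M_r\ \text{ for all }s,\quad\text{and in particular}\quad\phi_n(J_n)\subset J_{n+1}.
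\]
Some $J_n$ contains an element $a\neq0$. Choose a real $t$ with $a(t)\neq0$. For $m>\max(n,|t|)$, the element $\phi_{m-1}\cdots\phi_n(a)$ of $J_m$ contains $a$ as a block, so it does not vanish at $t$. By \ref{homotopy} 2, we get $\pi_{m+1}(J_{m+1})\neq0$. By \ref{KAn} 2, we get $J_{m+2}=A_{m+2}$. This holds for all large $m$, so $J=\wt A$.
\end{proof}

\begin{prop}\label{invariant}
The Elliott invariant of $A'$ is $R$-linearly isomorphic to
\[
(K_0(B),u,K_1(B),\Aff(\Delta),\rho).
\]
\end{prop}

\begin{proof}
We have $K_*(\wt A_n)=K_*(A_n)$ and $\Aff(\wt A_n)=\Aff(A_n)$. The morphisms $\wt\phi_n$ and $\phi_n$ agree in K-theory. So the K-theoretic part follows from \ref{KAn} and \ref{proj}.

For $\tau\in T(A_{n+1},p_{n+1})$, we have
\[
(\tau\tens\tau_\cZ)\circ\Phi_n=\int(\tau\tens\mathrm{tr})\circ H_{\sigma(x)}\,d\nu(x).
\]
Each trace under the integral belongs to $T(A_n,p_n)$, by homotopy invariance. It equals $\tau\circ\phi_n$ outside a set of measure at most $2^{-n}$. So the two unital positive maps $\Aff(A_n)\to\Aff(A_{n+1})$ induced by $\phi_n$ and $\wt\phi_n$ differ by at most $2^{1-n}$ in norm.

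Denote by $\phi_{n,m}$ and $\wt\phi_{n,m}$ the compositions of these maps. Since the errors are summable, the formula
\[
\phi_{n,\infty}(f)\longmapsto\lim_m\wt\phi_{m,\infty}\phi_{n,m}(f)
\]
defines a unital positive map between the two limits. The symmetric formula defines its inverse. This isomorphism respects the pairings, because the two systems agree on $K_0$. It is $R$-linear, because all the connecting maps are $R$-linear and the objects of $\cC$ act by positive, hence continuous, operators. We conclude by \ref{traces}.
\end{proof}

\begin{prop}\label{outer}
The dual action $\alpha$ on $\wt A$ is outer.
\end{prop}

\begin{proof}
As $\wt A$ is simple, the endomorphisms of $\alpha(\one)$ are scalars. By Frobenius reciprocity, it remains to exclude a nonzero morphism $\xi:\alpha(\one)\to\alpha(X)$ with $X\neq\one$ simple. We may assume that $\xi$ is an isometry. Then $\xi(p)^*\xi(p)=p$, and $(b\tens1_X)\xi(p)=\xi(p)b$ for all $b\in A'$.

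Choose $n$ and $\eta\in\M_k(\wt\bA_n(\Omega,\Omega X))$ with $\|\eta-\xi(p)\|\leqslant1/4$. Then
\[
p\eta^*\eta p\geqslant\tfrac9{16}\,p,\qquad\|(b\tens1_X)\eta-\eta b\|\leqslant\tfrac12\|b\|\quad\text{for all }b\in p\M_k(\wt A_n)p.
\]
These inequalities pass to the quotient $\bD_n\tens\cZ^{\tens n}$, and we now work there.

Let $z$ be the central projection of $D_n=\bigoplus_j\cC(U_{n,j}\Omega,U_{n,j}\Omega)$ onto the $\one$-isotypic subobjects. Since $p$ is full, the projection $b:=zp$ is nonzero. The range of $z\tens1_X$ is $X$-isotypic, so $(z\tens1_X)\eta z=0$. Hence $\eta b=(\eta b-(b\tens1_X)\eta)b$ has norm at most $1/2$. The first inequality gives $\|\eta b\|\geqslant3/4$, which is a contradiction.
\end{proof}

\subsection{Statement and proof}

\begin{thm}\label{main}
Let $\cC$ be a unitary fusion category with fusion ring $R$, and let $A$ be a stably finite classifiable C*-algebra. Suppose given right $R$-module structures on $K_0(A)$, $K_1(A)$ and $\Aff(A)$. Assume that the last one is admissible and that $\rho_A$ is $R$-linear. Then the following conditions are equivalent:
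\begin{enumerate}[label=(\roman*)]
\item these structures are induced by an outer action of $\cC$ on $A$;
\item these structures are induced by an action of $\cC$ on $A$;
\item the structure on $K_*(A)$ is induced by an action of $\cC$ on $A\tens\mathcal O_\infty$;
\item there is an action of $\cC$ on an algebra $B_0\in\cN$ with $K_*(B_0)\simeq K_*(A)$ as graded $R$-modules.
\end{enumerate}
\end{thm}

\begin{proof}
The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) are clear. Assume (iv). By \ref{duality}, there is a $\cC$-algebra $\bB$ with $B\in\cN$ and $K_*(B)=K_*(A)$ as $R$-modules. Let $\Delta$ be the simplex of tracial states of $A$, and choose $\Gamma$ as in \ref{Gamma} containing the range of $\rho_A$. We carry out the above construction with $\rho:=\rho_A$ and $u:=[1_A]$. The dual action on $\wt A$ is transported to its full corner $A'$, and it is outer by \ref{outer}. By \ref{simple}, \ref{invariant} and the classification theorem \ref{class}, there is an isomorphism $A'\simeq A$ which is $R$-linear on the Elliott invariants.
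\end{proof}

\section{Applications}

\subsection{Lifting actions of finite groups}

For a finite group $G$, let $\Hilb_G$ be the category of finite-dimensional $G$-graded Hilbert spaces. Its simple objects are denoted by $\GC_g$, and $c=|G|$. Theorem \ref{main} gives actions of $\Hilb_G$ by bimodules. To obtain an action of $G$ by automorphisms, we must also make the projection $p$ invariant. We let groups act on the right in this paragraph.

\begin{thm}\label{groups}
Let a finite group $G$ act on the Elliott invariant of a stably finite classifiable C*-algebra $A$. This action is induced by an action of $G$ on $A$ if, and only if, there is an action of $G$ on a unital algebra $B_0\in\cN$ and a $G$-equivariant isomorphism
\[
(K_0(B_0),[1],K_1(B_0))\simeq(K_0(A),[1],K_1(A)).
\]
The action on $A$ can then be chosen outer.
\end{thm}

\begin{proof}
The condition is necessary, with $B_0=A$. For the converse, let $\cC:=\Hilb_G$. Translation of the indices gives unitaries $v_g:\Omega\,\GC_g\to\Omega$. For every $\cC$-algebra $\bE$, the formula $a\mapsto v_g(a\tens1_{\GC_g})v_g^*$ defines an action of $G$ on $E$. It is natural in $\bE$, and its bimodules form the dual action. If $\bE$ is elementary, then $G$ permutes the simple summands of $E$ freely. In that case $K_0(E^G)\to K_0(E)$ is an order embedding.

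Let $\bB$ be associated with $B_0$ as in \ref{duality}. Then $B=B_0\tens\K(\ell^2(G))$ with the diagonal action. The projection onto the constant functions gives an invariant projection of $B$ of class $u=[1_A]$. The kernel of the surjection $P^G\to S^2(B^G)$ is contractible. So $u$ is the image of a class $\hat u\in K_0(P^G)$.

We now repeat the proof of \ref{proj} for $\hat u$, in the fixed-point algebras. The two positivity conditions in that proof concern $D_n$ and the scalar algebra. They hold for the fixed points, by the order embedding just mentioned. The rest of the proof only lifts a unitary from a finite-dimensional quotient, and taking fixed points preserves surjectivity. Thus $p_{n_0}$ can be chosen $G$-invariant.

Then $p$ is $G$-invariant, so $G$ acts on $A'=p\M_k(\wt A)p$. We conclude as in the proof of \ref{main}.
\end{proof}

\begin{cor}\label{blackadar}
Let $G$ be a finite group whose Sylow subgroups are cyclic. Every action of $G$ on the Elliott invariant of a classifiable C*-algebra is induced by an action on the algebra.

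In particular, let $A$ be a simple unital AF-algebra, and let $\sigma$ be an automorphism of $(K_0(A),K_0(A)_+,[1])$ with $\sigma^n=\id$. Then there is an automorphism $\beta$ of $A$ with $\beta^n=\id$ and $\beta_*=\sigma$.
\end{cor}

\begin{proof}
A classifiable algebra is purely infinite or stably finite. The first case is Katsura's theorem \ref{Katsura}. In the second case, that theorem provides the algebra $B_0$ required in \ref{groups}. A simple unital AF-algebra is either a matrix algebra, for which there is nothing to prove, or classifiable. Its traces are the states on $K_0$, so $\sigma$ acts on its Elliott invariant.
\end{proof}

\subsection{Case of the Jiang-Su algebra}

\begin{thm}\label{JS}
For a unitary fusion category $\cC$, the following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\cC$ has an outer action on $\cZ$;
\item $\cC$ has an action on $\cZ$;
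\item $\cC$ acts on UHF-algebras $\M_{\mathfrak n_1},\dots,\M_{\mathfrak n_l}$ of infinite type such that no prime divides all the $\mathfrak n_i$;
\item the dimensions $d(X)$ are integers, and $\cC$ acts on an algebra $B\in\cN$ with $K_1(B)=0$ and $K_0(B)=\Z$ in such a way that each object $X$ acts on $\Z$ by $d(X)$;
\item condition (iv) holds with $B=\mathcal O_\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
The implications (i) $\Rightarrow$ (ii) and (v) $\Rightarrow$ (iv) are trivial. Condition (ii) implies (iii) and (v), by tensoring with $\M_{2^\infty}$, $\M_{3^\infty}$ and $\mathcal O_\infty$. Condition (iv) implies (i) by Theorem \ref{main}.

Assume (iii). The ring $R$ acts on $K_0(\M_{\mathfrak n_i})\subset\Q$ through a character which is positive on the simple objects. By the Frobenius-Perron theorem, this character is $d$. So the $d(X)$ are rational algebraic integers.

For a set $S$ of primes, let $\Z_S$ be the ring of rationals whose denominator has no prime factor in $S$. Partition the primes into sets $S_1,\dots,S_l$ such that no prime of $S_i$ divides $\mathfrak n_i$. After tensoring with UHF-algebras, we may assume that $K_0(\M_{\mathfrak n_i})=\Z_{S_i}$. We apply \ref{duality} and \ref{P} with $\Delta$ a point and $\Gamma=\Q$. This gives surjective morphisms $\bP^i\to\bD$, with the same target, which induce the inclusions $\Z_{S_i}\subset\Q$.

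Let $\bB$ be the fibre product of the $\bP^i$ over $\bD$. Then $B\in\cN$. If $S$ and $S'$ are disjoint, we have $\Z_S+\Z_{S'}=\Q$ and $\Z_S\cap\Z_{S'}=\Z_{S\cup S'}$. The Mayer-Vietoris sequence and an induction on $l$ now give $K_1(B)=0$, and they identify $K_0(B)$ with the submodule $\Z$ of $K_0(D)=\Q$. This is (iv).
\end{proof}

\subsection{Case of a linking category}

A unitary fibre functor is an action on $\GC$, so it gives an outer action on $\cZ$ by \ref{JS}. We show that the converse fails.

\begin{nbs}\label{link}
Let $H$ be a subgroup of a finite group $G$. Put $H_1:=\{e\}$ and $H_2:=H$. Let $\mathcal L_{ij}$ be the category of finite-dimensional $G$-graded Hilbert spaces with commuting unitary actions of $H_i$ on the left and $H_j$ on the right, compatible with the grading. The balanced tensor products make $(\mathcal L_{ij})$ a linking category. Its diagonal corners are $\Hilb_G$ and a unitary fusion category $\cC(G,H):=\mathcal L_{22}$ of global dimension $|G|$.

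Let $G$ act on a separable C*-algebra $B$. For a Hilbert $B$-module $\mathcal E$, denote by $\mathcal E^g$ its twist by $g$. An object $X\in\mathcal L_{ij}$ sends an $H_i$-equivariant Hilbert module $\mathcal E$ to the $H_j$-equivariant module $(\bigoplus_g\mathcal E^g\tens X_g)^{H_i}$. These functors are compatible with the balanced tensor products. So the linking category acts on $B\oplus(B\rtimes H)$, and {\it its corner $\cC(G,H)$ acts on $B\rtimes H$}. This is the analogue of the passage between the two corners of a colinking groupoid in \cite{BC,Cr}; see also \S5 \cite{AKK}.
\end{nbs}

In this paragraph, the letter $p$ denotes a prime number.

\begin{prop}\label{sylow}
Let $H\neq\{e\}$ be a Sylow $p$-subgroup of $G$. Assume that the trivial module occurs exactly once as a composition factor of $\Fp[G/H]$. Then $\cC(G,H)$ has an outer action on $\cZ$.
\end{prop}

\begin{proof}
We construct actions of $G$ on AF-algebras $B$ such that $B\rtimes H$ is Morita equivalent to a UHF-algebra, and we apply \ref{link} and \ref{JS}.

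First, let $L$ be a subgroup of $G$ of order prime to $p$, and put $m_L:=[G:L]$. Let $B$ be the infinite tensor power of $\mathrm{End}(\ell^2(G/L))$, with the product action. The group $H$ acts freely on $G/L$, so $\ell^2(G/L)$ is a multiple of its regular representation. The group $K_0(B\rtimes H)$ is the limit of copies of the representation ring of $H$ under multiplication by this representation. It is therefore $\Z[1/m_L]$, with its usual order. So $\cC(G,H)$ acts on $\M_{m_L^\infty}$.

Next, let $G$ act on $\Z^{H\backslash G}$ by right translations, and let $M$ be the sublattice of functions of sum zero. Let $\varepsilon:\Z G\to\Z$ be the augmentation. We claim that some $w\in\Z G$ annihilates $M$ and satisfies $p\nmid\varepsilon(w)$. Suppose not. Then the trivial module $\Fp$ is a quotient of the image $\Lambda$ of $\Z G$ in $\mathrm{End}(M)$. Now $\Lambda\tens\Q$ is a direct summand of a multiple of $M\tens\Q$. By the Brauer-Nesbitt theorem, $\Fp$ is then a composition factor of $M/pM$. So it occurs twice in $\Fp[G/H]$, against the hypothesis.

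By adding a multiple of $\sum_gg$, we can assume that all coefficients $w_g$ of $w$ are positive. Put $m:=\varepsilon(w)$; it is still prime to $p$. Since $w$ annihilates $M$, all entries of its matrix on $\Z^{H\backslash G}$ are equal to $m/[G:H]$. Consider the embedding
\[
C(G)\to C(G)\tens\M_m\,;\ f\mapsto\diag\big(f(\,\cdot\,g),\text{ repeated }w_g\text{ times}\big)_{g\in G}.
\]
It commutes with left translations. Let $B$ be the limit obtained by iterating it. Then $K_0(B\rtimes H)=\varinjlim(\Z^{H\backslash G},w)=\Z[1/m]$, with its usual order. So $\cC(G,H)$ acts on $\M_{m^\infty}$.

No prime divides $m$ and all the $m_L$. Indeed, $p$ does not divide $m$, and a prime $\ell\neq p$ does not divide $m_L$ when $L$ is a Sylow $\ell$-subgroup. Hence condition (iii) of \ref{JS} holds.
\end{proof}

\begin{thm}\label{galois}
Let $p\geqslant13$ be a prime, $G:=\mathrm{SL}_2(\Fp)$ and $H$ the subgroup of upper unitriangular matrices. The unitary fusion category $\cC(G,H)$ has an outer action on $\cZ$, and it has no fibre functor.
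\end{thm}

\begin{proof}
The subgroup $H$ is a Sylow subgroup of order $p$, and $G/H=\Fp^2\setminus\{0\}$. The module of $\Fp$-valued functions on this set is the direct sum of the spaces $M_k$ of homogeneous functions of degree $k$, for $0\leqslant k\leqslant p-2$. Each $M_k$ has dimension $p+1$.

For $0\leqslant k\leqslant p-1$, the homogeneous polynomials of degree $k$ form a simple module $N_k$ of dimension $k+1$. We have $N_k\subset M_k$. The pairing $(f,f')\mapsto\sum_vf(v)f'(v)$ gives a surjection $M_k\to N_{p-1-k}^*$. It vanishes on $N_k$, because a homogeneous polynomial of degree $p-1$ has sum zero over $\Fp^2$. By counting dimensions, the composition factors of $M_k$ are $N_k$ and $N_{p-1-k}^*$. So the trivial module occurs exactly once, and \ref{sylow} gives the action.

Suppose that $\cC(G,H)$ has a fibre functor. By \ref{Ostrik}, there is a subgroup $L$ with $G=HL$ and $|H\cap L|$ a square. Then $H\cap L$ is trivial and $L$ has index $p$. It contains a Sylow 2-subgroup of $G$, hence the centre. So $\mathrm{PSL}_2(\Fp)$ has a subgroup of index $p$. This contradicts Galois's theorem \ref{Gal}.
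\end{proof}

\section{Appendix}

\subsection{Results on C*-algebras}

\begin{thm}[\cite{GLN,EGLN,TWW,CETWW}; see also \cite{CGSTW}]\label{class}
Every isomorphism between the Elliott invariants of two stably finite classifiable C*-algebras is induced by an isomorphism of the algebras.
\end{thm}

\begin{thm}[\cite{EHS}]\label{EHS}
Let $\Delta$ be a metrizable Choquet simplex and $\Gamma\subset\Aff(\Delta)$ a countable dense subgroup with the strict order. Then $\Gamma$ is a dimension group. In particular, every positive homomorphism $\beta:\Z^k\to\Gamma$ is a composition of positive homomorphisms $\beta_1:\Z^k\to\Z^l$ and $\beta_2:\Z^l\to\Gamma$ with $\ker\beta_1=\ker\beta$.
\end{thm}

\begin{thm}[\cite{RS,CH}; cf.\ \S\S23 and 25 \cite{Bl}]\label{CH}
Let $B\in\cN$ and let $F$ be a separable C*-algebra. Every homomorphism $K_0(B)\to K_0(F)$ is induced by an asymptotic morphism from $S^2B$ to $F\tens\K$, that is, by a *-homomorphism $S^2B\to\mathfrak A(F\tens\K)$.
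\end{thm}

\begin{thm}[\cite{Vo}]\label{Voi}
The cone over a separable C*-algebra is quasidiagonal. In other words, it admits a sequence of completely positive contractions into matrix algebras which is asymptotically multiplicative and asymptotically isometric.
\end{thm}

\begin{thm}[\cite{JSu,RW,TW}]\label{Zfacts}
The algebra $\cZ$ is classifiable, has a unique tracial state $\tau_\cZ$, and is KK-equivalent to $\GC$ through its unit. It contains unitally every dimension drop algebra with coprime parameters, hence the algebras $Z_r$ of \ref{tilde}. The class of separable $\cZ$-stable C*-algebras is closed under Morita equivalence and countable inductive limits.
\end{thm}

\begin{thm}[\cite{Ka}]\label{Katsura}
Let $G$ be a finite group whose Sylow subgroups are cyclic, and let $A\in\cN$ be unital, simple and purely infinite. Every action of $G$ on $(K_0(A),[1],K_1(A))$ is induced by an action on $A$.
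\end{thm}

\subsection{Results on finite groups}

\begin{thm}[\cite{Os}]\label{Ostrik}
The category $\cC(G,H)$ has a fibre functor if, and only if, there are a subgroup $L\subset G$ with $G=HL$ and a $2$-cocycle $\psi$ on $L$ such that the twisted group algebra $\GC_\psi[H\cap L]$ is a matrix algebra.
\end{thm}

\begin{thm}[Galois; cf.\ II.8.28 \cite{Hu}]\label{Gal}
If $p>11$ is a prime, then $\mathrm{PSL}_2(\Fp)$ has no subgroup of index $p$.
\end{thm}

\end{document}
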